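\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{A dimension-free bound for coloring the cube and waists of connected fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a $d$-dimensional cube is cut into $n^d$ equal small cubes and these are colored in $m+1\le d$ colors, then some monochromatic connected component has at least $n^{d-m}$ small cubes, provided $n\ge 82$. For every $n$ there is a component with at least $\frac13 n^{d-m}$ small cubes. The same method gives sharp waist inequalities for a single connected component of a fiber.
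\end{abstract}

\maketitle

\section{Introduction}

Cut the cube $Q=[0,1]^d$ into $n^d$ equal closed small cubes and color them. By the Lebesgue covering theorem, $d$ colors do not suffice to keep the monochromatic connected components of bounded size as $n$ grows. Matou\v{s}ek and P\v{r}\'{\i}v\v{e}tiv\'y~\cite{matpri2008}, and independently Kanel-Belov (see~\cite{kar2013}), asked for a quantitative version of this fact:

\begin{ques}
How many small cubes must the largest monochromatic connected component contain when $m+1\le d$ colors are used?
\end{ques}

For $m=d-1$ the HEX lemma~\cite{gale1979} gives the lower bound $n$. For $m=1$ the bound $n^{d-1}-d^2n^{d-2}$ was proved in~\cite{matpri2008}. Karasev~\cite{kar2013} and Matdinov~\cite{matd2013} proved a bound $f(d,m)n^{d-m}$ for all $m$. Matdinov's coefficient is not explicit. Karasev's coefficient is
$$
f(d,m)=\left((m+1)!\binom dm 4^m\right)^{-1}
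$$
for large $n$, and we know of no later improvement. He also raised the question of an estimate independent of $d$. We remove the dependence on both $d$ and $m$:

\begin{thm}
\label{cube-color}
Let $0\le m<d$. Suppose that the $n^d$ small cubes of $Q$ are colored so that no point of $Q$ has more than $m+1$ colors.
\begin{itemize}
\item[(a)] If $n\ge 82$ or $m\ge 510$, then some monochromatic connected component consists of at least
$$
n^{d-m}
$$
small cubes.
\item[(b)] For all $n$ and $m$, some monochromatic connected component consists of at least $\frac13 n^{d-m}$ small cubes.
\end{itemize}
\end{thm}

\begin{rem}
As in~\cite{kar2013}, two small cubes are adjacent when they share at least one point. The hypothesis certainly holds if there are only $m+1$ colors in total.
\end{rem}

\begin{rem}
Number the small cubes by integer vectors $(a_1,\ldots,a_d)$, and color each by the least residue modulo $m+1$ that does not occur among $a_1,\ldots,a_m$. In this standard example every component has at most $m^mn^{d-m}$ cubes. So the bound in (a) is attained for $m\le1$, and $1$ is the best coefficient that does not depend on $m$. For a fixed $m\ge2$ and large $n$ the best coefficient lies between $1$ and $m^m$; we do not determine it.
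\end{rem}

\begin{rem}
We actually prove the bound $n^{d-m}$ whenever $n\ge 13\ln(m+2)$ or $\left(\frac n{n-1}\right)^m\ge m+1$. This leaves out finitely many pairs $(n,m)$, for which we only prove (b).
\end{rem}

Theorem~\ref{cube-color} is a discrete relative of the waist theorem of Gromov~\cite{grom2003,mem2011}, which implies that a generic smooth map $S^d\to\R^m$ has a fiber of volume at least $\vol_{d-m}S^{d-m}$. It was posed as an open problem in~\cite{kar2013} to bound from below the volume of a \emph{connected component} of a fiber. Our method solves this problem with sharp constants, and the target may be any space of dimension $m$. Below $Z$ is a metric space of covering dimension at most $m$.

\begin{thm}
\label{body-waist}
Let $\mu$ be a probability measure with a log-concave density on a convex body $K\subset\R^d$, and let $f:K\to Z$ be continuous. Then some connected component $F$ of some fiber of $f$ satisfies
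$$
\mu\bigl((1-t)F+tK\bigr)\ge t^m\quad\text{for all } t\in(0,1).
$$
\end{thm}

\begin{thm}
\label{sph-waist}
Let $m<d$ and let $f:S^d\to Z$ be continuous. Then some connected component $F$ of some fiber of $f$ satisfies
$$
\limsup_{\epsilon\to+0}\frac{\vol U_\epsilon F}{\omega_m\epsilon^m}\ge\vol_{d-m}S^{d-m}.
$$
Here $U_\epsilon F$ is the closed $\epsilon$-neighborhood of $F$ in the unit sphere $S^d$, and $\omega_m$ is the volume of the unit ball of $\R^m$.
\end{thm}

For a piecewise smooth $F$ of dimension $d-m$, the left-hand side in Theorem~\ref{sph-waist} is $\vol_{d-m}F$. Coordinate projections of the cube and of the sphere show that both theorems are sharp for every $m<d$. For whole fibers of maps to $\R^m$ or to manifolds, inequalities of the kind in Theorem~\ref{body-waist} are due to Klartag~\cite{kla2017} and to Akopyan and Karasev~\cite[Theorem~5.4]{ak2017}. For polyhedral targets, estimates that are not sharp were given in~\cite{ahk2019,host2026}.

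The proofs in~\cite{kar2013,matd2013} fill cycles and lose a factor in each of $m$ steps. We use instead Gromov's idea~\cite{grom2003,kla2017} of localizing a measure to $m$-dimensional ``pancakes''. In his argument the pancakes form a partition, which is found by a theorem of Borsuk--Ulam type and requires a manifold as the target. Here we construct a continuous family of pancakes parametrized by the nerve of a covering, and then apply the Brouwer fixed point theorem. The pancakes are obtained by multiplying the measure repeatedly by affine functions. This device is borrowed from Eldan's stochastic localization~\cite{eld2013}, which Klartag~\cite{kla2018} applied to waists of holomorphic maps.

\section{Localization in families of measures}

A probability measure on $\R^N$ is \emph{log-concave} if it has a log-concave density on some affine subspace. We always take this density upper semicontinuous, so that it attains its maximum. We need the following facts, due to Pr\'ekopa~\cite{pre1973} and Borell~\cite{bor1974}. Marginals of integrable log-concave functions are log-concave. Weak limits of log-concave probability measures are log-concave. Finally, a log-concave measure $\nu$ satisfies
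\begin{equation}
\label{prekopa}
\nu\bigl((1-s)A+sA'\bigr)\ge\nu(A)^{1-s}\nu(A')^s
\end{equation}
for convex Borel sets $A,A'$ and $0<s<1$. In particular, $\nu(x+A)$ is a log-concave function of $x$.

In this section $K\subset\R^N$ is a convex body and $Y$ is a finite simplicial complex of dimension at most $m$ with vertex set $I$. We write points of $Y$ in barycentric coordinates $y=(y_i)_{i\in I}$ and put $\supp y=\{i:y_i>0\}$.

\begin{defn}
A \emph{family of measures} $p_y$, $y\in Y$, consists of probability measures on $K$ that have log-concave densities with respect to the Lebesgue measure of $\R^N$, these densities depending continuously on $y$ in $L^1(K)$. A \emph{family of functions} $g_y$ is a uniformly bounded family depending continuously on $y$ in $L^1(K)$.
\end{defn}

For such families $\int g_y\,dp_y$ is continuous in $y$.

\begin{defn}
A probability measure is \emph{$\epsilon$-thin} if the $\epsilon$-neighborhood of some affine subspace of dimension at most $m$ has measure at least $1-\epsilon$.
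\end{defn}

If measures on $K$ are $\epsilon$-thin with $\epsilon\to0$, then any weak limit of them is supported in an affine subspace of dimension at most $m$. To see this, pass to a subsequence along which the subspaces converge.

Let $D$ denote the closed Euclidean unit ball, and let $\gamma_j(r)$ be the standard Gaussian measure of the centered ball of radius $r$ in $\R^j$. The first lemma is standard in this subject (compare~\cite{grom2003,kla2017}).

\begin{lem}
\label{peak}
Let a probability measure $\nu$ on $\R^j$ have density $\rho(z)=e^{-a|z|^2/2}u(z)$, where $a>0$ and $u$ is log-concave. If $z_0$ is a maximum point of $\rho$, then $\nu(z_0+rD)\ge\gamma_j(r\sqrt a)$ for all $r>0$.
\end{lem}

\begin{proof}
The function $v(z)=\rho(z)e^{a|z-z_0|^2/2}$ is log-concave, and $v(z)\le v(z_0)e^{a|z-z_0|^2/2}$. Hence $v$ does not increase along rays from $z_0$. So on every such ray the share of the mass within distance $r$ of $z_0$ is at least what it would be for constant $v$. It remains to integrate in polar coordinates.
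\end{proof}

The next lemma is our main tool.

\begin{lem}
\label{localization}
Let $\mu_y$ be a family of measures and $g_y$ a family of functions with $\int g_y\,d\mu_y<0$ for all $y\in Y$. Then for every $\epsilon>0$ there is a family of $\epsilon$-thin measures $p_y=u_y\mu_y$, with log-concave factors $u_y$, such that $\int g_y\,dp_y<0$ for all $y\in Y$.
\end{lem}

\begin{rem}
For a segment $Y$ this is a form of the localization lemma of Lov\'asz and Simonovits~\cite{ls1993}.
\end{rem}

\begin{proof}
We may assume that $N>m$ and, after rescaling, that the diameter of $K$ is at most $1/2$.

We first describe one step, associated with a linear subspace $E\subset\R^N$ of dimension $m+1$. Let $p_y$ be a family of measures with $\int g_y\,dp_y<0$. By compactness, $\int g_y\,dp_y\le-\eta$ for some $\eta>0$ and all $y$. Let $b_y$ be the barycenter of $p_y$, and let $w_y$ be the orthogonal projection to $E$ of the vector
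$$
\int(x-b_y)g_y(x)\,dp_y(x).
$$
Since $\dim Y<\dim E$, general position gives a continuous map $\tilde w:Y\to E\setminus\{0\}$ with $|\tilde w_y-w_y|<\eta$. The unit vector $\theta_y=-\tilde w_y/|\tilde w_y|$ then satisfies $\langle\theta_y,w_y\rangle<\eta$. The step consists of multiplying $p_y$ by
$$
\ell_y(x)=1+\langle\theta_y,x-b_y\rangle.
$$
On $K$ we have $1/2\le\ell_y\le3/2$, and $\int\ell_y\,dp_y=1$. So we obtain a family of measures again, and
$$
\int g_y\ell_y\,dp_y=\int g_y\,dp_y+\langle\theta_y,w_y\rangle<0.
$$
The Hessian of $-\ln\ell_y$ is $\ell_y^{-2}\,\theta_y\otimes\theta_y\ge\frac49\,\theta_y\otimes\theta_y$. Therefore $\ell_y(x)e^{\langle\theta_y,x\rangle^2/5}$ is log-concave on $K$.

Now start from $\mu_y$ and make $R$ steps with each of the $\binom N{m+1}$ coordinate subspaces $E$ of dimension $m+1$. Fix $y$. The resulting measure $p_y$ has density $e^{-A(x)/5}$ times a log-concave function, where $A(x)=\sum\langle\theta,x\rangle^2$ and the sum is over the unit vectors used in all the steps.

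Let $L$ be any $(m+1)$-dimensional linear subspace, and write $\pi_L$ for the orthogonal projection to $L$. By the Cauchy--Binet formula, the squared determinants of the maps $\pi_L:E\to L$ sum to $1$ over the coordinate subspaces $E$. The singular values of these maps are at most $1$. Hence for some $E$ we have $|\pi_L\theta|^2\ge\binom N{m+1}^{-1}$ for all unit vectors $\theta\in E$, and the trace of $A|_L$ is at least $R\binom N{m+1}^{-1}$. Take $L$ spanned by the eigenvectors of $A$ with the $m+1$ smallest eigenvalues. It follows that all but the $m$ smallest eigenvalues of $A$ are at least
$$
a=\frac R{m+1}\binom N{m+1}^{-1}.
$$

Thus $A(x)\ge a|\pi_Tx|^2$ for some subspace $T$ of dimension $N-m$. The marginal of $p_y$ on $T$ then has density $e^{-a|z|^2/5}$ times a log-concave function. By Lemma~\ref{peak}, the $\epsilon$-neighborhood of some translate of $T^\perp$ has measure at least $\gamma_{N-m}(\epsilon\sqrt{2a/5})$. This exceeds $1-\epsilon$ when $R$ is large, uniformly in $y$.
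\end{proof}

We now show that a thin measure gives a large mass to many small copies of $K$. Put $B=(-1,1)^N$. For $x\in K$, $t\in(0,1)$ and $\delta>0$ define the \emph{window}
$$
W_{t,\delta}(x)=(1-t)x+tK+2\delta B.
$$
By (\ref{prekopa}), the mass of $W_{t,\delta}(x)$ under a log-concave measure is a log-concave function of $x$. The use of a homothety below follows~\cite[Lemma~5.5]{ak2017}.

\begin{lem}
\label{windows}
For every $\delta\in(0,1/30)$ there is $\epsilon>0$ with the following property. If $p$ is an $\epsilon$-thin probability measure with a log-concave density on $K$, then the set
$$
\{x\in K:\ p(W_{t,\delta}(x))>t^m-\delta\ \text{ for all } t\in(0,1)\}
$$
has $p$-measure greater than $1/3$.
\end{lem}

\begin{proof}
First let $\nu$ be a log-concave measure on $K$ with density $\rho$ on an affine subspace of dimension $j\le m$. Put $\psi=\ln\rho$, $H=\int\psi\,d\nu$ and $G=\{\psi\ge H\}$. Jensen's inequality gives $\int\rho^t=\int\rho^{t-1}\,d\nu\ge e^{(t-1)H}$. So for $x\in G$, integrating over the part of $K$ in the subspace, we get
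\begin{equation}
\label{homothety}
\nu\bigl((1-t)x+tK\bigr)\ge t^j\int\rho\bigl((1-t)x+tz\bigr)\,dz\ge t^j\rho(x)^{1-t}\int\rho^t\ge t^m.
\end{equation}

The function $\phi(a)=\nu\{\psi\ge a\}$ is log-concave by (\ref{prekopa}). As for any tail function, $\nu\{\phi(\psi)\le u\}\le u$ for all $u\in[0,1]$. By Jensen's inequality again,
$$
\ln\nu(G)=\ln\phi(H)\ge\int\ln\phi(\psi)\,d\nu\ge\int_0^1\ln u\,du=-1.
$$

Suppose now that the lemma fails for a sequence $p_l$ of $(1/l)$-thin measures. We may assume that $p_l$ converges weakly to a measure $\nu$ as above. Weak convergence implies convergence in the Prokhorov metric, so for large $l$ we have $p_l(A+\delta B)>\nu(A)-\delta$ for all Borel sets $A$. In particular, $p_l(G+\delta B)>1/e-\delta>1/3$. If $x\in K$ lies in $x'+\delta B$ with $x'\in G$, then
$$
W_{t,\delta}(x)\supset(1-t)x'+tK+\delta B,
$$
and (\ref{homothety}) gives $p_l(W_{t,\delta}(x))>t^m-\delta$. This is a contradiction.
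\end{proof}

We finish the section with two topological lemmas. The first is well known.

\begin{lem}
\label{selection}
Let $\Gamma_y\subset K$, $y\in Y$, be nonempty convex sets such that $\{y:x\in\Gamma_y\}$ is open for every $x\in K$. Then there is a continuous map $x:Y\to K$ with $x(y)\in\Gamma_y$ for all $y$.
\end{lem}

\begin{proof}
Finitely many sets $\{y:x_l\in\Gamma_y\}$ cover $Y$. Put $x(y)=\sum_l\chi_l(y)x_l$, where $\{\chi_l\}$ is a subordinate partition of unity.
\end{proof}

In all our applications $\Gamma_y$ is given by finitely many inequalities of the form $p_y(W(x))>c$, where $p_y$ is a family of measures and $W(x)$ is a translate of a fixed convex set, depending affinely on $x$. Convexity and openness are then automatic, and only nonemptiness needs to be checked.

\begin{defn}
A continuous map $h:Y\to Y$ is \emph{face-preserving} if $\supp h(y)\subset\supp y$ for all $y$.
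\end{defn}

\begin{lem}
\label{coincidence}
Let $x:Y\to K$ and $\Phi:K\to Y$ be continuous and let $h:Y\to Y$ be face-preserving. Then $\Phi(x(y))=h(y)$ for some $y\in Y$.
\end{lem}

\begin{proof}
Fix $\eta>0$. Put $J=\bigl[\frac\eta{1+\eta},\frac{1+\eta}\eta\bigr]^I$ and define $w:Y\to J$ by $w_i(y)=\frac{y_i+\eta}{h_i(y)+\eta}$. To a pair $(z,u)\in K\times J$ assign the point $y\in Y$ with coordinates proportional to $u_i\Phi_i(z)$, and then the pair $(x(y),w(y))$. By the Brouwer theorem this map of $K\times J$ to itself has a fixed point. For the corresponding $y$, the vector $\Phi(x(y))$ is proportional to the vector with coordinates
$$
\frac{y_i}{w_i(y)}=h_i(y)+\frac\eta{y_i+\eta}\bigl(y_i-h_i(y)\bigr).
$$
Let $\eta\to0$ along a sequence for which these points $y$ converge to some $y^*$. The last summand tends to zero. This is clear if $y_i^*>0$, and if $y_i^*=0$ it follows from $h_i(y^*)=0$. Hence $\Phi(x(y^*))=h(y^*)$.
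\end{proof}

\section{Proof of Theorem~\ref{cube-color}}

The cases $m=0$ and $n=1$ are trivial, so assume $m\ge1$ and $n\ge2$. Let $C_i$, $i\in I$, be the monochromatic components, viewed as closed subsets of $Q$; we may assume $|I|\ge2$. Components of the same color are disjoint, so no point lies in more than $m+1$ of the $C_i$. Put $v=\max_i\vol C_i$. We have to compare $v$ with $n^{-m}$.

When $n$ is small compared to $m$, no topology is needed. The following lemma is a discrete form of the Brunn--Minkowski count used in~\cite{vw2023}.

\begin{lem}
\label{counting}
If $\left(\frac n{n-1}\right)^m\ge m+1$, then $v\ge n^{-m}$. In particular, this holds if $m\ge n\ln(m+1)$.
\end{lem}

\begin{proof}
If $n=2$, then all small cubes share a point and $v\ge\frac1{m+1}\ge2^{-m}$. Let $n\ge3$ and $\alpha=\ln(n-1)/\ln n\in(0,1)$. For a union $C$ of $|C|$ small cubes, let $V(C)$ be the number of vertices of the partition that lie in $C$ and in the interior of $Q$. We claim that $V(C)\ge|C|^\alpha$.

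Use induction on $d$, the case $d=0$ being trivial. Let $c_1,\ldots,c_n$ be the numbers of cubes of $C$ in the $n$ layers orthogonal to the last axis, and let $c_b$ be the smallest of these numbers. Counting vertices in the $n-1$ hyperplanes between the layers, we obtain
$$
V(C)\ge\sum_{a=1}^{n-1}\max(c_a,c_{a+1})^\alpha\ge\sum_{a\ne b}c_a^\alpha.
$$
The function $(\sum z_a^\alpha)^{1/\alpha}$ is superadditive on the nonnegative orthant, and $(n-1)^{1/\alpha}=n$. Hence
$$
\Bigl(\sum_{a\ne b}c_a^\alpha\Bigr)^{1/\alpha}\ge(n-1)^{1/\alpha}c_b+\sum_{a\ne b}(c_a-c_b)=|C|,
$$
which proves the claim.

Let $M=vn^d$ be the size of the largest component. Then
$$
(m+1)(n-1)^d\ge\sum_iV(C_i)\ge\sum_i|C_i|^\alpha\ge n^dM^{\alpha-1}.
$$
Since $\frac n{n-1}=n^{1-\alpha}$, the hypothesis gives $M^{1-\alpha}\ge n^{(1-\alpha)(d-m)}$, as required. The last assertion follows from $\frac n{n-1}>e^{1/n}$.
\end{proof}

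For larger $n$ the plan is to find a window of large mass that is covered by components of small mass. A window may meet $m+1$ components, so a direct application of Section~2 loses the factor $m+1$. To avoid this we add one coordinate for each component, and use these coordinates to single out one component most of the time. Exponential shifts of this kind are familiar from randomized graph decompositions~\cite{mpx2013}.

Let $Y$ be the $m$-skeleton of the simplex with vertex set $I$. Let $Q'=[0,1]^I$, and let $\sigma$ be the product probability measure on $Q'$ whose factors have density proportional to $(m+2)^{-s}$ on $[0,1]$. It is log-concave. For $\lambda\in Y$ and $s\in Q'$ put
$$
b_i(\lambda,s)=3(m+1)\lambda_i+s_i,\qquad\Delta_i(\lambda,s)=b_i(\lambda,s)-\max_{j\ne i}b_j(\lambda,s).
$$
Some coordinate of $\lambda$ is at least $\frac1{m+1}$, so
\begin{equation}
\label{off-support}
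\Delta_i(\lambda,s)\le-2\quad\text{for } i\notin\supp\lambda.
\end{equation}
For a fixed $\lambda$ the sets $\{s:\Delta_i>0\}$ are pairwise disjoint, and every level set of $\Delta_i$ has measure zero.

\begin{lem}
\label{ties}
For all $\lambda\in Y$ and $r_1,r_2\in[0,1]$,
$$
\sum_{i\in I}\sigma\{s:-r_1\le\Delta_i(\lambda,s)\le r_2\}\le2\left((m+2)^{r_1+r_2}-1\right).
$$
\end{lem}

\begin{proof}
Direct integration shows that for $0\le\alpha\le\beta\le1$
$$
\sigma\{\alpha\le s_i\le\beta\}=\left((m+2)^{\beta-\alpha}-1\right)\left(\sigma\{s_i>\beta\}+\frac1{m+1}\right).
$$
Fix all coordinates except $s_i$. The condition $-r_1\le\Delta_i\le r_2$ defines either the empty set or a segment $[\alpha,\beta]\subset[0,1]$ of length at most $r_1+r_2$, and $\Delta_i>0$ for $s_i\in(\beta,1]$. So the $i$th summand is at most
$$
\left((m+2)^{r_1+r_2}-1\right)\left(\sigma\{\Delta_i>0\}+\frac1{m+1}\right).
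$$
By (\ref{off-support}), at most $m+1$ summands are nonzero. Summing over them gives the result.
\end{proof}

Now fix a number $c\in(0,n^{-m})$, to be specified later. Choose $t\in(0,1/n)$ and $\delta\in(0,1/30)$ such that
$$
t^m-\delta>c\quad\text{and}\quad t+5\delta\le1/n.
$$
The windows of $Q$ and $Q'$ with these parameters are
$$
W(x)=(1-t)x+(-2\delta,t+2\delta)^d,\qquad W'(s)=(1-t)s+(-2\delta,t+2\delta)^I,
$$
and the windows of $Q\times Q'$ are the products $W(x)\times W'(s)$.

The open cube $W(x)$ has side less than $1/n$. So the small cubes that it meets have a common point, and it meets at most $m+1$ components. Therefore
$$
\Phi_i(x)=\frac{\vol(W(x)\cap C_i)}{\vol(W(x)\cap Q)}
$$
defines a continuous map $\Phi:Q\to Y$. The set $\supp\Phi(x)$ consists exactly of the components that meet $W(x)$.

\begin{lem}
\label{covered}
Let $\lambda:Y\to Y$ be face-preserving and let $(x,s):Y\to Q\times Q'$ be continuous. Then there are $y\in Y$ and a nonempty set $\tau\subset\supp\lambda(y)$ such that
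$$
W(x(y))\cap Q\subset\bigcup_{i\in\tau}C_i,
$$
and for all $i\in\tau$ and $s'\in W'(s(y))\cap Q'$ we have
$$
\Delta_i(\lambda(y),s')\ge-1/n,\qquad\text{and}\qquad\Delta_i(\lambda(y),s')\le1/n\ \text{ if }\ |\tau|\ge2.
$$
\end{lem}

\begin{proof}
Put $a_i(y)=b_i\bigl(\lambda(y),(1-t)s(y)\bigr)$. Let $h(y)$ be the point with barycentric coordinates proportional to
$$
\max\Bigl(0,\ a_i(y)-\max_ja_j(y)+\delta\Bigr).
$$
By (\ref{off-support}) we have $\supp h(y)\subset\supp\lambda(y)$, so $h$ is a face-preserving map of $Y$. Lemma~\ref{coincidence} gives $y$ with $\Phi(x(y))=h(y)$. Put $\tau=\supp h(y)$; the required inclusion follows.

For $i\in\tau$ the difference $a_i-\max_{j\ne i}a_j$ is greater than $-\delta$, and it is less than $\delta$ if $|\tau|\ge2$. For $s'\in W'(s(y))\cap Q'$, all the numbers $b_j(\lambda(y),s')-a_j(y)$ lie in $(-2\delta,t+2\delta)$. So $\Delta_i(\lambda(y),s')$ is within $t+4\delta$ of that difference, and it remains to recall that $t+5\delta\le1/n$.
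\end{proof}

\begin{proof}[Proof of part (b)]
If $m\ge2^n-1$, then $\frac m{\ln(m+1)}\ge\frac{2^n-1}{n\ln2}\ge n$ and Lemma~\ref{counting} applies. So let $m+2\le2^n$. Suppose that $3v<n^{-m}$, and take $c\in(3v,n^{-m})$. Put
$$
T_i(y)=\{s\in Q':\Delta_i(y,s)\ge-1/n\},\qquad g_y=\sum_i\one_{C_i\times T_i(y)}-c.
$$
This is a family of functions on $Q\times Q'$, because the level sets of $\Delta_i$ have measure zero. By Lemma~\ref{ties} with $r_1=1/n$ and $r_2=0$,
$$
\sum_i\sigma(T_i(y))\le1+2\left((m+2)^{1/n}-1\right)\le3.
$$
Hence the integral of $g_y$ with respect to $\vol\times\sigma$ is at most $3v-c<0$.

Lemmas~\ref{localization}, \ref{windows} and~\ref{selection} now give a family of measures $q_y$ on $Q\times Q'$ and a continuous map $(x,s):Y\to Q\times Q'$ such that
\begin{equation}
\label{final}
\sum_iq_y\bigl(C_i\times T_i(y)\bigr)<c<q_y\bigl(W(x(y))\times W'(s(y))\bigr)\quad\text{for all } y\in Y.
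\end{equation}
Apply Lemma~\ref{covered} with $\lambda(y)=y$. For some $y$, the part of the window $W(x(y))\times W'(s(y))$ inside $Q\times Q'$ is covered by the sets $C_i\times T_i(y)$. This contradicts (\ref{final}).
\end{proof}

To remove the factor $3$ we localize twice. The first localization excludes windows that lie in a single component. The second then has to deal only with the rare event $|\Delta_i|\le1/n$.

\begin{proof}[Proof of part (a)]
Assume first that $n\ge13\ln(m+2)$. Suppose that $v<n^{-m}$, and take $c\in(v,n^{-m})$.

Apply Lemma~\ref{localization} to the Lebesgue measure on $Q$ and the functions $\sum_iy_i\one_{C_i}-c$, with $\epsilon$ given by Lemma~\ref{windows}. We obtain a family of measures $p_y$ on $Q$ such that $\sum_iy_ip_y(C_i)<c$, and such that the convex set
$$
G_y=\{x\in Q:p_y(W(x))>c\}
$$
has $p_y(G_y)>1/3$. The numbers $y_i\max(0,c-p_y(C_i))$ are not all zero. Normalizing them, we get a face-preserving map $\lambda:Y\to Y$ with
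\begin{equation}
\label{light}
p_y(C_i)<c\quad\text{for all } i\in\supp\lambda(y).
\end{equation}

Let $\mu_y$ be the product of $\sigma$ and the normalized restriction of $p_y$ to $G_y$. Its density is log-concave. To check continuity, note that as $y\to y_0$ we have $\one_{G_y}(x)\to\one_{G_{y_0}}(x)$ unless $p_{y_0}(W(x))=c$. Since $G_{y_0}$ is nonempty, log-concavity puts all such exceptional $x$ on the boundary of $G_{y_0}$, which has measure zero. Thus $\mu_y$ is a family of measures on $Q\times Q'$.

This time put
$$
T_i(y)=\{s\in Q':|\Delta_i(\lambda(y),s)|\le1/n\},\qquad g_y=\sum_i\one_{C_i\times T_i(y)}-c.
$$
Since $2/13<\ln(7/6)$, Lemma~\ref{ties} gives
$$
\sum_i\sigma(T_i(y))\le2\left((m+2)^{2/n}-1\right)\le2\left(e^{2/13}-1\right)<\frac13.
$$
By (\ref{off-support}), the set $T_i(y)$ is empty unless $i\in\supp\lambda(y)$. Together with (\ref{light}) this yields
$$
\int g_y\,d\mu_y\le\frac c{p_y(G_y)}\sum_i\sigma(T_i(y))-c<0.
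$$

Apply Lemma~\ref{localization} again, with $\epsilon$ given by Lemma~\ref{windows} for $Q\times Q'$. We obtain a family of measures $q_y$ concentrated on $G_y\times Q'$ with $\int g_y\,dq_y<0$. The points $(x,s)$ with $q_y(W(x)\times W'(s))>c$ form a set of positive $q_y$-measure, so one of them has $x\in G_y$. By Lemma~\ref{selection} there is a continuous map $(x,s):Y\to Q\times Q'$ that satisfies (\ref{final}) with the new sets $T_i(y)$, and also
\begin{equation}
\label{in-G}
p_y\bigl(W(x(y))\bigr)>c\quad\text{for all } y\in Y.
\end{equation}

Take $y$ and $\tau$ from Lemma~\ref{covered}. If $\tau=\{i\}$, then $W(x(y))\cap Q\subset C_i$, and (\ref{in-G}) contradicts (\ref{light}). If $|\tau|\ge2$, then the part of $W(x(y))\times W'(s(y))$ inside $Q\times Q'$ is covered by the sets $C_i\times T_i(y)$, which contradicts (\ref{final}). Hence $v\ge n^{-m}$ whenever $n\ge13\ln(m+2)$.

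It remains to check the ranges. If $m\le510$ and $n\ge82$, then $n>13\ln512\ge13\ln(m+2)$. If $m\ge510$, then $13\ln^2(m+2)\le m$. So in this case either $n\ge13\ln(m+2)$, or $n\ln(m+1)\le m$ and Lemma~\ref{counting} applies.
\end{proof}

\section{Proof of Theorems~\ref{body-waist} and~\ref{sph-waist}}

We first pass from components of fibers to the nerve of a covering.

\begin{lem}
\label{nerve}
Let $X$ be a compact metric space and let $f:X\to Z$ be continuous. Suppose that an open neighborhood $U_F$ is given for every connected component $F$ of every fiber. Then there are a finite simplicial complex $Y$ of dimension at most $m$, a continuous map $\Phi:X\to Y$, and components $F_i$ indexed by the vertices of $Y$, such that $\Phi_i(x)>0$ implies $x\in U_{F_i}$.
\end{lem}

\begin{proof}
In a compact metric space, every component has a base of neighborhoods that are both open and closed. So each fiber $f^{-1}(z)$ splits into finitely many disjoint compact sets, each lying in some $U_F$. Enlarge them to disjoint open subsets of $X$ with the same property. Their union contains $f^{-1}(V_z)$ for some open neighborhood $V_z$ of $z$.

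The compact set $f(X)$ has a finite open covering of multiplicity at most $m+1$ that refines $\{V_z\}$. The preimage of each member of this covering splits into finitely many disjoint open sets, each lying in some $U_F$. All these sets form a covering of $X$ of multiplicity at most $m+1$. Let $Y$ be its nerve and $\Phi$ a subordinate partition of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{body-waist}]
Assume the contrary. Since the components are compact, each $F$ has numbers $t_F\in(0,1)$, $\delta_F\in(0,1/30)$ and a neighborhood $U_F$ in $K$ such that
$$
A_F=(1-t_F)U_F+t_FK+2\delta_FB\quad\text{satisfies}\quad\mu(A_F)<t_F^m-\delta_F.
$$
Apply Lemma~\ref{nerve}, and write $t_i,U_i,A_i$ for the data of $F_i$. Put $\delta=\min_i\delta_{F_i}$ and $c_i=t_i^m-\delta$. Lemmas~\ref{localization}, \ref{windows} and~\ref{selection} give a family of measures $p_y$ and a continuous map $x:Y\to K$ with
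$$
\sum_iy_i\bigl(p_y(A_i)-c_i\bigr)<0\qquad\text{and}\qquad p_y\bigl(W_{t_i,\delta}(x(y))\bigr)>c_i\ \text{ for all } i.
$$
The map $x\circ\Phi:K\to K$ has a fixed point $z$. Put $y=\Phi(z)$. For every $i\in\supp y$ we have $x(y)=z\in U_i$, so $W_{t_i,\delta}(x(y))\subset A_i$ and $p_y(A_i)>c_i$. This contradicts the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sph-waist}]
For $m=0$ the map $f$ is constant, so let $m\ge1$. Let $\gamma$ be the standard Gaussian measure on $\R^{d+1}$. For $U\subset S^d$ put $\hat U=\{Rz:R\ge0,\ z\in U\}$. We first show that some component $F$ satisfies
\begin{equation}
\label{cone}
\gamma(\hat F+rD)\ge\gamma_m(r)\quad\text{for all } r>0.
\end{equation}

Assume the contrary. Then each $F$ has numbers $r_F,\delta_F>0$ and a neighborhood $U_F$ such that
$$
A_F=\hat U_F+(r_F+\delta_F)D\quad\text{satisfies}\quad\gamma(A_F)<\gamma_m(r_F)-\delta_F.
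$$
Apply Lemma~\ref{nerve}, write $r_i,U_i,A_i$ for the data of $F_i$, and put $\delta=\min_i\delta_{F_i}$ and $c_i=\gamma_m(r_i)-\delta$. Let $K$ be a centered ball so large that the normalized restriction $\mu$ of $\gamma$ to $K$ still has $\mu(A_i)<c_i$ for all $i$.

We claim that, for small $\epsilon$, every $\epsilon$-thin probability measure $p=u\mu$ with log-concave $u$ has a point $x\in K$ such that
\begin{equation}
\label{ball-mass}
p\bigl(x+(r_i+\delta)D\bigr)>c_i\quad\text{for all } i.
\end{equation}
Otherwise, take counterexamples $p_l$ with $\epsilon\to0$ that converge weakly to a measure $\nu$. After normalization the measures $e^{|x|^2/2}p_l$ are log-concave, and hence so is $e^{|x|^2/2}\nu$. Thus Lemma~\ref{peak} applies to $\nu$, with $a=1$, on an affine subspace of dimension $j\le m$. It gives $x\in K$ with $\nu(x+r_iD)\ge\gamma_j(r_i)\ge\gamma_m(r_i)$ for all $i$. Then (\ref{ball-mass}) holds for $p_l$ when $l$ is large, which proves the claim.

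By Lemmas~\ref{localization} and~\ref{selection}, there are a family of measures $p_y$ with $\sum_iy_i(p_y(A_i)-c_i)<0$ and a continuous map $x:Y\to K$ such that (\ref{ball-mass}) holds for $p_y$ and $x(y)$. Consequently,
\begin{equation}
\label{avoid}
\text{for every } y\in Y\text{ there is } i\in\supp y\text{ with } x(y)\notin\hat U_i.
\end{equation}
In particular $x(y)\ne0$. The map $x/|x|:Y\to S^d$ is null-homotopic because $\dim Y<d$. So its composition with $\Phi$ is a null-homotopic map $S^d\to S^d$, and it has a fixed point $z$. For $y=\Phi(z)$ we get $x(y)\in\hat U_i$ for all $i\in\supp y$, contrary to (\ref{avoid}). This proves (\ref{cone}).

Let $F$ satisfy (\ref{cone}), and let $M$ be the upper limit in the statement of the theorem. We may assume that $M$ is finite. Then $\vol U_\epsilon F\le M'\epsilon^m$ for some $M'$ and all $\epsilon>0$. In polar coordinates, (\ref{cone}) becomes
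$$
\gamma_m(r)\le\gamma(rD)+(2\pi)^{-\frac{d+1}2}\int_r^\infty R^de^{-R^2/2}\vol U_{\arcsin(r/R)}F\,dR.
$$
Divide by $\omega_mr^m$ and let $r\to0$. The integrand is bounded by a constant times $R^{d-m}e^{-R^2/2}$, so Fatou's lemma gives
$$
(2\pi)^{-\frac m2}\le(2\pi)^{-\frac{d+1}2}M\int_0^\infty R^{d-m}e^{-R^2/2}\,dR=\frac{(2\pi)^{-\frac m2}M}{\vol_{d-m}S^{d-m}}.
$$
Hence $M\ge\vol_{d-m}S^{d-m}$.
\end{proof}

\end{document}
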